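\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

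\begin{document}

\title{Convergence towards Hartree Dynamics with a Bound State:\\
Uniform Bounds in Time and Phase Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons in $\R^3$ in the mean-field regime, with a weak and possibly
singular interaction in $L^1\cap L^2$ and an external potential with one bound
state. The Hartree solution splits into a bound part, which never disperses, and
radiation. We prove that, up to one random phase between the two parts, it
describes the many-body evolution for all times: the fraction of excited
particles is $O(1/N)$ uniformly in $t$. The phase is negligible for
$t\ll\sqrt N$. At $t\sim\sqrt N$ it becomes a nondegenerate Gaussian, so the
condensate fragments and the usual Hartree approximation fails. A qualitative
uniform-in-time result is also proved for positive definite interactions of any
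strength.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the long-time behavior of $N$ identical bosons in $\R^3$ that
move in an external potential $U$ and interact through a pair potential
$\lambda V$. On the symmetric space $L^2_s(\R^{3N})$ the mean-field Hamiltonian is
\begin{equation}
H_N=\sum_{j=1}^N h_j+\frac{\lambda}{N}\sum_{i<j}V(x_i-x_j),\qquad h=-\Delta+U .
\end{equation}
Throughout, $U$ is a real Schwartz function and $V\in L^1(\R^3)\cap L^2(\R^3)$ is
real and even. For $\|\varphi\|=1$ let
$\psi_{N,t}=e^{-\ii tH_N}\varphi^{\otimes N}$, and let $\gamma^{(k)}_{N,t}$ be its
$k$-particle marginal density, normalized to have trace one. At any fixed time,
$\gamma_{N,t}^{(k)}$ converges to $\kb{\varphi_t}{\varphi_t}^{\otimes k}$, where
$\varphi_t$ solves the Hartree equation
\begin{equation}\label{eq:hartree}
\ii\partial_t\varphi_t=h\varphi_t+\lambda(V*|\varphi_t|^2)\varphi_t,
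\qquad\varphi_0=\varphi .
\end{equation}

Results of this kind go back to Hepp \cite{Hepp}, Spohn \cite{Spohn}, and
Erd\H{o}s and Yau \cite{EY}. Explicit rates were found by Rodnianski and Schlein
\cite{RS} and, with a counting method, by Pickl \cite{Pickl} and Knowles and Pickl
\cite{KP}. The optimal rate $1/N$ was proved in \cite{ES} for bounded
interactions, in \cite{CLS} for the Coulomb interaction, and by Chen, Lee and Lee
\cite{CLL} for $V\in L^2+L^\infty$. The constants in these bounds grow at least
exponentially in $t$, so they give no information beyond $t\sim\log N$.

Bounds that are uniform in time were obtained by Lee \cite{Lee}, by Dietze and Lee
\cite{DL}, and, for the Bogoliubov approximation, by Nam, Rademacher and Soffer
\cite{NRS}. They rely on the decay of $\|\varphi_t\|_\infty$: the whole gas
disperses, and the interaction switches itself off. At the other extreme,
Benedikter, Boccato and Morellini \cite{BBM} reach $t\ll\sqrt N$ in norm for a
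stationary condensate on the torus. None of these results applies to a condensate
that is neither stationary nor completely dispersing, which is the typical
situation as soon as $U$ binds particles. This is the case we treat. We assume:
\begin{itemize}
\item[(A1)] $h$ has exactly one eigenvalue $e_0$, and $e_0<0$. Zero is not a
resonance. We write $\phi_0>0$ for the normalized eigenfunction.
\item[(A2)] $\varphi$ is a normalized Schwartz function, and
$m_0:=|\ip{\phi_0}{\varphi}|^2\in(0,1)$.
\end{itemize}
For small $\lambda$ and $|z|\le1$, let $Q[z]=z\phi_0+O(\lambda)$ be the nonlinear
bound state of \eqref{eq:hartree} with $\ip{\phi_0}{Q[z]}=z$ (see Section
\ref{sec:hartree}). Set
\[
z_t=\ip{\phi_0}{\varphi_t},\qquad Q_t=Q[z_t],\qquad \eta_t=\varphi_t-Q_t,\qquad
\varphi_t^\theta=e^{\ii\theta}Q_t+\eta_t .
\]
The radiation $\eta_t$ disperses, while $\|Q_t\|^2\to m_\infty\in(0,1)$. Our main
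result is the following.

\begin{thm}\label{thm:main}
Assume (A1) and (A2). There are $\lambda_0>0$ and constants $C,C_k$ with the
following property. For $|\lambda|\le\lambda_0$, every $N$ and every $t\ge0$,
there exist a random unit vector $u\in L^2(\R^3)$ and a random angle
$\theta=\theta_{N,t}\in[-\pi,\pi]$ such that, for $k\le N$,
\begin{equation}\label{eq:main}
\Tr\Big|\gamma^{(k)}_{N,t}-\E\,\kb uu^{\otimes k}\Big|\le\frac{C_k}N,\qquad
\E\|u-\varphi_t^\theta\|^2\le\frac CN,\qquad
\E\,\theta^2\le\frac{C(1+t^2)}N .
\end{equation}
In particular, if $P_t$ projects onto $\operatorname{span}\{Q_t,\eta_t\}$ and
$\rho_{N,t}$ is the density of $\gamma_{N,t}^{(1)}$, then
\begin{gather}
\sup_{t\ge0}\Tr(1-P_t)\gamma^{(1)}_{N,t}\le\frac CN,\qquad
\sup_{t\ge0}\big\|\rho_{N,t}-|\varphi_t|^2\big\|_{1}\le\frac C{\sqrt N},
\label{eq:cor1}\\
1-\ip{\varphi_t}{\gamma^{(1)}_{N,t}\varphi_t}\le\frac{C(1+t^2)}N .\label{eq:cor2}
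\end{gather}
\end{thm}

Thus the expected number of particles outside the two Hartree modes is bounded
uniformly in $N$ and $t$, and the usual Hartree approximation holds for
$t\ll\sqrt N$. The next theorem shows that this time scale is sharp and that
$\theta$ cannot be removed from \eqref{eq:main}.

\begin{thm}\label{thm:phase}
Assume in addition that $V_0:=\int(V*\phi_0^2)\phi_0^2\neq0$ and that
$\lambda\ne0$ is sufficiently small. There is $\mathsf d>0$ such that, whenever
$t_N/\sqrt N\to s\in[0,\infty)$, the angle $\theta_{N,t_N}$ converges in law,
modulo $2\pi$, to a centered Gaussian of variance $\mathsf d^2s^2$. In particular,
at $t=t_N$ and in trace norm,
\[
\gamma^{(1)}_{N,t}=\kb{Q_t}{Q_t}+\kb{\eta_t}{\eta_t}
+e^{-\mathsf d^2s^2/2}\big(\kb{Q_t}{\eta_t}+\kb{\eta_t}{Q_t}\big)+o(1).
\]
Moreover, $\mathsf d/|\lambda V_0|\to\sqrt{m_0(1-m_0)}$ as $\lambda\to0$.
\end{thm}

For $s>0$ this density matrix has two macroscopic eigenvalues, so no one-particle
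wave function describes it. The effect is the phase diffusion predicted for
trapped condensates by Lewenstein and You \cite{LY} and by Wright, Walls and
Garrison \cite{WWG}.

The qualitative part of Theorem \ref{thm:main} is not restricted to weak coupling.
For positive definite interactions it holds for every finite-energy Hartree
solution that relaxes to a ground state.

\begin{thm}\label{thm:soft}
Do not assume (A1), (A2), or that $\lambda$ is small. Suppose that $\lambda V$ has
nonnegative Fourier transform and that $0<Q\in H^2$ solves
$(h+\lambda V*Q^2)Q=\mu Q$ with $\mu<0$. Let $\varphi\in H^1$ be normalized, and
suppose that
$\|\varphi_t-e^{\ii\vartheta_t}Q-e^{\ii t\Delta}\varphi_+\|_{H^1}\to0$ as
$t\to\infty$, for some real $\vartheta_t$ and some $\varphi_+\neq0$. Put
$\varphi_t^\theta=\varphi_t+(e^{\ii\theta}-1)e^{\ii\vartheta_t}Q$. Then, for
every $k$,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \inf_\nu\ \Tr\Big|\gamma^{(k)}_{N,t}
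-\int\kb{\varphi_t^\theta}{\varphi_t^\theta}^{\otimes k}\,\mathrm d\nu(\theta)\Big|=0,
\]
where $\nu$ ranges over the probability measures on the circle.
\end{thm}

A Gronwall estimate is uniform in time only if its coefficient is integrable, and
the interaction inside the bound part does not decay. We therefore control that
part by the conserved energy, in the spirit of \cite{Weinstein,BS}. The radiation
carries an energy of order $N$. We subtract it from $H_N$ by means of observables
whose time derivatives are $O(t^{-3/2})$ in operator norm, as in Cook's method.

The first obstacle is that the relative phase drifts by $t/\sqrt N$. The error
$t^{-3/2}\theta^2$ is then not integrable. The circle $\{\varphi_t^\theta\}$ must
be replaced by one that is invariant up to $O(t^{-3})$, and the Lyapunov
functional must be fitted to it (Lemmas \ref{lem:circle} and \ref{lem:L}). The
second obstacle is that for $t\gtrsim\sqrt N$ there is no condensate around which
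to expand. We write the state as a mixture of condensates by conditioning on a
measurement of half of the particles. This device comes from de Finetti theorems
\cite{KR,BH}; in the form of Lemma \ref{lem:cond} it costs only $O(1/N)$.

Section \ref{sec:prelim} contains the estimates on the Hartree flow and a calculus
for observables. In Section \ref{sec:proof} we deduce Theorems \ref{thm:main} and
\ref{thm:phase} from two propositions, and prove Theorem \ref{thm:soft}. The
propositions are proved in Section \ref{sec:lemmas}.

\begin{rem}
Theorems \ref{thm:main} and \ref{thm:phase} cover
$V(x)=\pm|x|^{-\beta}e^{-|x|}$ with $0\le\beta<3/2$. We do not determine the law
of $\theta$ for $t\gg\sqrt N$. If $u$ is replaced by $\varphi_t^\theta$ in the
first bound of \eqref{eq:main}, the trace norm error that we obtain is
$C_kN^{-1/2}$, again uniformly in $t$.
\end{rem}

\begin{rem}[Notational Remark]
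We write $\|\cdot\|$ for $L^2$ and operator norms, $q_v=1-\kb vv$, and
\[
F=F(t)=(1+t)^{-3/2}.
\]
The index $t$ is often dropped. Constants are independent of $N$, $t$ and, except
in the proof of Theorem \ref{thm:soft}, of $\lambda$. We may assume that $N$ is
large. A scalar or a function of $x$, depending on $t$ and possibly on $\theta$,
is $\cO(F^j)$ if it is bounded by $CF^j$ (in $L^2$, for a function)
\emph{together with its derivatives} in $t,\theta,x$. Only a fixed finite number
of derivatives is used in the paper, and the Sobolev index $\ell$ below is fixed
large enough to provide them. The plain symbol $O(\cdot)$ says nothing about
derivatives.
\end{rem}

\section{Preliminary}\label{sec:prelim}

\subsection{Dispersive estimates for the Hartree evolution}\label{sec:hartree}

Let $Y=H^\ell\cap W^{\ell,1}$, $Z=H^\ell+W^{\ell,\infty}$ and $P_c=q_{\phi_0}$.
Under (A1), the wave operators of $h$ and their adjoints are bounded on $W^{k,p}$
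for all $k\ge0$ and $1\le p\le\infty$ \cite{Yajima}. Hence $e^{-\ii th}$ is
uniformly bounded on $H^\ell$, and
\begin{equation}\label{eq:disp}
\|e^{-\ii th}P_c\|_{Y\to Z}\le CF,\qquad
\|(h-w)^{-1}P_c\|\le C/|w|\quad\text{on $Y$ and on $Z$, for }\Re w<0 .
\end{equation}
Put $\cG(a,b,c)=(V*(a\bar b))c$ and $\cG(u)=\cG(u,u,u)$. Since $V\in L^1$, the
Leibniz rule shows that $\cG$ is bounded as a map
\begin{equation}\label{eq:tri}
Y\times Z\times Z\to Y,\qquad H^\ell\times H^\ell\times Z\to Y,\qquad
H^\ell\times Z\times Z\to H^\ell,
\end{equation}
with the arguments in any order. For small real $\epsilon$, the implicit function
theorem gives a smooth real solution $(\chi,\mu)\in P_cY\times\R$ near $(0,e_0)$ of
\[
(h-\mu)\chi=-\epsilon P_c\cG(\phi_0+\chi),\qquad
\mu=e_0+\epsilon\ip{\phi_0}{\cG(\phi_0+\chi)} .
\]
Taking $\epsilon=\lambda|z|^2$, we define $Q[z]=z(\phi_0+\chi)$. It solves
$hQ+\lambda\cG(Q)=\mu Q$. From now on $\mu$ is evaluated at $z=z_t$. The first
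lemma follows the usual argument for small solitary waves \cite{SW,PW,GNT}.

\begin{lem}\label{lem:decay}
For small $\lambda$ and all $t\ge0$,
\[
\|\eta\|_{H^\ell}\le C,\qquad\|\eta\|_Z\le CF,\qquad
\|(\ii\partial_t-h)\eta\|_Y+|\ii\dot z-\mu z|\le C|\lambda|F .
\]
The same bounds hold for time derivatives, with $\ell$ lowered by two for each
derivative.
\end{lem}

\begin{proof}
Let $R=\lambda(\cG(Q_t+\eta)-\cG(Q_t))$, and let $dQ$ be the real differential of
$z\mapsto Q[z]$. Since $dQ(\ii z)=\ii Q[z]$, equation \eqref{eq:hartree} becomes
\[
\ii\dot z=\mu z+\ip{\phi_0}R,\qquad
(\ii\partial_t-h)\eta=R-\ii\,dQ(-\ii\ip{\phi_0}R).
\]
The last expression lies in $\ran P_c$ because $\eta$ does. By \eqref{eq:tri},
$\|R\|_Y\le C|\lambda|(1+\|\eta\|_{H^\ell})^2\|\eta\|_Z$. Let
$S(t)=\sup_{[0,t]}(\|\eta\|_{H^\ell}+F^{-1}\|\eta\|_Z)$. Duhamel's formula,
\eqref{eq:disp} and $\int_0^tF(t-s)F(s)\,\mathrm ds\le CF(t)$ give
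$S\le C+C|\lambda|(1+S)^3$. By continuity, $S$ is bounded for small $\lambda$.
Time derivatives are estimated by differentiating the equations.
\end{proof}

Consequently $|z|^2=m_0+O(\lambda)$ and $\|\eta\|^2=1-m_0+O(\lambda)$, and both
have time derivative $\cO(F)$. Write $z=|z|e^{\ii\vartheta}$ and $Q=Q[|z|]$, so
that $Q$ is real and $Q_t=e^{\ii\vartheta}Q$. Let $Q'$ and $\mu'$ be the
derivatives with respect to the mass $\|Q\|^2$, and put
$Q_t'=e^{\ii\vartheta}Q'$. Define
\[
B\xi=\lambda(V*(Q\xi))Q,\qquad M=h+\lambda V*Q^2-\mu+B .
\]
Then
\begin{equation}\label{eq:kernel}
(M-B)Q=0,\qquad(M+B)Q'=\mu'Q,\qquad\ip{Q'}Q=\tfrac12 .
\end{equation}
Also $\mu'=\mu'_\infty+O(|\lambda|(1+t)^{-1/2})$ for a constant
$\mu'_\infty=\lambda V_0+O(\lambda^2)$.

The functions $\varphi_t^\theta$ solve \eqref{eq:hartree} only up to $\cO(F)$. We
improve this by adding a second harmonic.

\begin{lem}\label{lem:circle}
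There are unit vectors $v_t^\theta=\varphi_t^\theta+\lambda\cO(F)$,
$\theta\in\R/2\pi\mathbb Z$, such that $v_t^0=\varphi_t$ and
\begin{equation}\label{eq:defect}
\ii\partial_tv^\theta=hv^\theta+\lambda\cG(v^\theta)+\cO(F^2).
\end{equation}
Up to $\cO(F^4)$, $v^\theta$ is a trigonometric polynomial in $\theta$ of fixed
degree.
\end{lem}

\begin{proof}
Let $\xi=e^{-\ii\vartheta}\eta$, $\vec\xi=(\xi,\bar\xi)$,
$\beta=\dot\vartheta+\mu=\cO(F)$ and $\varsigma=\operatorname{diag}(1,-1)$. By
\eqref{eq:tri}, all terms that are at least quadratic in $\xi$ are $\cO(F^2)$.
Hence
\begin{equation}\label{eq:bdg}
\ii\partial_t\vec\xi=\sH\vec\xi+\beta\varsigma\vec\xi+\beta(Q,-Q)-\ii(\dot Q,\dot Q)+\cO(F^2),
\qquad\sH=\begin{pmatrix}M&B\\-B&-M\end{pmatrix}.
\end{equation}
The function $\dot Q$ is a multiple of $Q'$. By \eqref{eq:kernel}, the vectors
$(Q,-Q)$ and $(\dot Q,\dot Q)$ lie in $\ker\sH^2$, and $(Q,Q)\in\ker\sH^*$.

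Let $\sH_0=\varsigma(h-\mu)$. The difference $\sH-\sH_0$ is $O(\lambda)$ on $L^2$
and as a map $Z\to Y$. On the line $\Re w=|e_0|/2$, oriented downwards, the
resolvent of $\sH_0$ is $O(1/|w|)$ on $L^2$, $Y$ and $Z$, by \eqref{eq:disp}. A
Neumann series therefore shows that the strong principal value
\[
\Pi=\frac12+\frac1{2\pi\ii}\,\mathrm{p.v.}\!\int_{\Re w=|e_0|/2}(w-\sH)^{-1}\,\mathrm dw
\]
exists, and that $\Pi-\operatorname{diag}(P_c,0):Z\to Y$ is $O(\lambda)$ and smooth
in $\lambda|z|^2$. The operator $\Pi$ commutes with $\sH$ and vanishes on
$\ker\sH^2$, and $\Pi^*(Q,Q)=0$.

Define $(\xi^+,\overline{\xi^-})=\Pi\vec\xi$,
$\eta^\pm=e^{\ii\vartheta}\xi^\pm$ and $\eta^0=\varphi_t-\eta^+-\eta^-$. Then
$\eta^+-\eta$, $\eta^-$ and $\eta^0-Q_t$ are $\lambda\cO(F)$, also in the norm of
$Y$. We apply $\Pi$ to \eqref{eq:bdg}. Since $\dot\Pi\vec\xi$ and
$\beta[\Pi,\varsigma]\vec\xi$ are $\cO(F^2)$, we obtain
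\begin{equation}\label{eq:pm}
\ii\partial_t\eta^\pm=(M+\mu)\eta^\pm+e^{2\ii\vartheta}B\overline{\eta^\mp}+\cO(F^2).
\end{equation}
Put $\zeta=\eta^++e^{2\ii\theta}\eta^-$ and
$u^\theta=e^{\ii\theta}\eta^0+\zeta$. By \eqref{eq:tri},
\[
hu^\theta+\lambda\cG(u^\theta)=e^{\ii\theta}\big(h\eta^0+\lambda\cG(\eta^0)\big)
+(M+\mu)\zeta+e^{2\ii(\theta+\vartheta)}B\bar\zeta+\cO(F^2).
\]
In view of \eqref{eq:pm}, the defect of $u^\theta$ in the Hartree equation is
$e^{\ii\theta}R_t+\cO(F^2)$, with $R_t$ independent of $\theta$. The defect
vanishes at $\theta=0$, so $R_t=\cO(F^2)$.

The second Fourier coefficient of $\|u^\theta\|^2$ is
$\ip{\eta^+}{\eta^-}=\cO(F^2)$. The first is
$\ip{\xi^+}Q+\ip Q{\xi^-}+\cO(F^2)$, which is $\cO(F^2)$ because $\Pi^*(Q,Q)=0$.
Thus $\|u^\theta\|=1+\cO(F^2)$. We also have $\|u^\theta\|=1+\lambda\cO(F)$,
because $\eta\perp\phi_0$. So $v^\theta=u^\theta/\|u^\theta\|$ satisfies
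\eqref{eq:defect}, and
$v^\theta=\frac12(3-\|u^\theta\|^2)u^\theta+\cO(F^4)$.
\end{proof}

We call $\{v_t^\theta\}_\theta$ \emph{the circle}.

\subsection{Observables and Fock space estimates}

An \emph{observable} of degree $k$ is a bounded operator $b$ on $L^2_s(\R^{3k})$.
We identify it with the function $b(u)=\ip{u^{\otimes k}}{bu^{\otimes k}}$ on the
unit sphere, and we set
\[
\wh b=\binom Nk^{-1}\sum_{|S|=k}b_S,
\]
where $b_S$ acts on the particles in $S$. The expectation of $\wh b$ in a bosonic
state is $\av b=\Tr b\gamma^{(k)}$. Raising the degree by tensoring with the
identity changes neither $b(u)$ nor $\wh b$. Sums and products of observables
always mean sums and products of functions. Counting overlapping subsets gives
\begin{equation}\label{eq:prod}
\|\wh b\,\wh{b'}-\wh{bb'}\|\le C\|b\|\|b'\|/N .
\end{equation}
Here and below, constants depend on the degrees.

Let $b$ be real and $\|v\|=1$. The gradient $\nabla b(v)\perp v$ is defined by
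$db(v)\zeta=2\Re\ip{\nabla b(v)}\zeta$ for $\zeta$ tangent to the sphere. We call
$(b(v),\nabla b(v))$ the \emph{jet} of $b$ at $v$. The one-particle observable
\[
J_vb=b(v)+\kb{\nabla b(v)}v+\kb v{\nabla b(v)}
\]
has the same jet. A complex observable is split into real and imaginary parts.

\begin{lem}\label{lem:taylor}
For real $b$ and $\Psi\in L^2_s(\R^{3N})$,
\begin{equation}\label{eq:taylor1}
\|(\wh b-\wh{J_vb})\Psi\|\le C\|b\|\,\|(\wh{q_v}+N^{-1})\Psi\| .
\end{equation}
Consequently, in any bosonic state,
\begin{equation}\label{eq:taylor2}
|\av{b-J_vb}|\le C\|b\|(\av{q_v}+N^{-1}),\qquad
|\av{J_vb}-b(v)|\le2\|\nabla b(v)\|\av{q_v}^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Write $\wh b-\wh{J_vb}$ as $(N-k)!/N!$ times a normally ordered expression in $k$
creation and $k$ annihilation operators. Insert $a_x=v(x)a(v)+a_x^\perp$. The terms
with $j\le1$ operators of type $\perp$ vanish, because the jet of $b-J_vb$ does. We
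have $\|a(v)\|\le\sqrt N$, and the number operator of $v^\perp$ is $N\wh{q_v}$. The
standard number estimate thus bounds a term with $j\ge2$ such operators by
$C\|b\|\|(\wh{q_v}+N^{-1})^{j/2}\Psi\|$. This proves \eqref{eq:taylor1}. The bounds
\eqref{eq:taylor2} follow from the operator monotonicity of the square root and
from the Cauchy--Schwarz inequality.
\end{proof}

Let $\cX(u)=-\ii(hu+\lambda\cG(u))$, and let $Db=\partial_tb+db(\cX)$ be the
derivative along the Hartree flow. A time-dependent observable is \emph{regular}
if it is a finite sum of monomials $c\prod_i\ip u{g_i}\ip{g_i'}u$ in which
$c,g_i,g_i'$ are $\cO(1)$. It is \emph{slow} if, in addition, each monomial has
one of the following properties:
\begin{itemize}
\item[(a)] one of $c,g_i,g_i'$ is $\cO(F)$;
\item[(b)] $|\dot c|\le CF$, and each of its vectors satisfies
$\|g\|_\infty+\|(\ii\partial_t-h)g\|\le CF$.
\end{itemize}

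\begin{lem}\label{lem:heis}
If $b$ is regular, then $Db$ is an observable, and
\[
\|Db\|+N\big\|\partial_t\wh b+\ii[H_N,\wh b]-\wh{Db}\big\|\le C .
\]
If $b$ is slow, the right-hand side can be replaced by $CF$.
\end{lem}

\begin{proof}
Let $V_{ij}=V(x_i-x_j)$. Compress the operators
\[
b_1=\partial_tb+\ii\sum_{j\le k}[h_j,b],\qquad
b_2=\ii\lambda\sum_{j\le k}[V_{j,k+1},b],\qquad
b_3=\ii\lambda\sum_{i<j\le k}[V_{ij},b]
\]
to the symmetric subspaces. Then $Db=b_1+b_2$, and
$\partial_t\wh b+\ii[H_N,\wh b]=\wh{b_1}+(1-k/N)\wh{b_2}+N^{-1}\wh{b_3}$. Each
$V_{ij}$ acts on at least one of the vectors in a monomial, and
$\|V_{12}(g\otimes\xi)\|\le\|V\|_2\|g\|_\infty\|\xi\|$. Both bounds follow.
\end{proof}

We will compute the jet of $Db$ on the circle from the jet of $b$. Extend $b$ off
the sphere to be homogeneous of degree zero. By Lemma \ref{lem:circle},
$v=v_t^\theta$ satisfies $\partial_tv=\cX(v)+\varrho$, where $\varrho=\cO(F^2)$
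vanishes at $\theta=0$. The chain rule gives
\begin{equation}\label{eq:chain}
\begin{aligned}
Db(v)&=\tfrac{\mathrm d}{\mathrm dt}[b(v)]-db(v)\varrho,\\
d(Db)(v)&=\tfrac{\mathrm d}{\mathrm dt}[db(v)]+db(v)\circ d\cX(v)-d^2b(v)(\varrho,\cdot).
\end{aligned}
\end{equation}
In particular, if the jet of $b$ at $\varphi_t$ vanishes for all $t$, so does the
jet of $Db$. Take $b=q_{\varphi_t}$. Lemmas \ref{lem:taylor} and \ref{lem:heis}
and Gronwall's lemma give the familiar fixed-time bound
\begin{equation}\label{eq:finite}
\|(\wh{q_{\varphi_t}}+N^{-1})e^{-\ii tH_N}\Psi\|\le e^{Ct}\|(\wh{q_\varphi}+N^{-1})\Psi\| .
\end{equation}

A \emph{decomposition} of a normalized $\Psi\in L^2_s(\R^{3N})$ is a family of
bosonic states $\Gamma_y$ of $N'\ge N/2$ particles, indexed by a finite probability
space, with $\E\,\Gamma_y=\gamma_\Psi^{(N')}$. We write $\gamma_y$ for the
one-particle marginal of $\Gamma_y$.

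\begin{lem}\label{lem:cond}
Let $P$ be an orthogonal projection of rank two. Every normalized $\Psi$ has a
decomposition with $\E\det(P\gamma_yP)\le C/N$, where the determinant is taken on
$\ran P$ and $C$ is universal.
\end{lem}

\begin{proof}
Let $\sigma_1,\sigma_2,\sigma_3$ be Pauli matrices on $\ran P$, extended by zero.
Choose three disjoint groups of $n=\lfloor N/6\rfloor$ particles, and measure
$\sigma_j$ on each particle of the $j$-th group. Let $y$ be the list of outcomes,
$s_j$ the mean outcome in the $j$-th group, and $\Gamma_y$ the conditional state of
the other particles. With $c_j=\av{\sigma_j\otimes\sigma_j}_\Psi$, symmetry gives
$\E[s_j\Tr\sigma_j\gamma_y]=c_j$ and $\E s_j^2\le c_j+2/n$. Hence
\[
\E(\Tr\sigma_j\gamma_y)^2\ge2\,\E[s_j\Tr\sigma_j\gamma_y]-\E s_j^2\ge c_j-2/n .
\]
On symmetric tensors, $\sum_j\sigma_j\otimes\sigma_j=P\otimes P$. By the
Cauchy--Schwarz inequality and \eqref{eq:prod}, it follows that
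$\E(\Tr P\gamma_y)^2\le\sum_jc_j+C/N$. It remains to use
$4\det(P\gamma P)=(\Tr P\gamma)^2-\sum_j(\Tr\sigma_j\gamma)^2$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

\subsection{Distance from the circle and the phase observable}

For a normalized $\Psi$ of finite energy, define
\begin{equation}\label{eq:delta}
\varepsilon_t(\Psi)=\av{q_{\varphi_t}}_\Psi,\qquad
\delta_t(\Psi)=\inf\Big\{\frac1N+\E\Tr q_v(1-\Delta)q_v\gamma_y\Big\},
\quad v=v_t^{\theta_y}.
\end{equation}
The infimum is over all decompositions of $\Psi$ and all angles
$\theta_y\in[-\pi,\pi]$. We call the expression in braces the \emph{cost}. The
quantity $\varepsilon_t$ is Pickl's functional \cite{Pickl}, while $\delta_t$
ignores displacements along the circle.

By Lemma \ref{lem:circle}, $|\ip{\varphi_t}{v^\theta}|^2$ differs from
$1-2m_0(1-m_0)(1-\cos\theta)$ by $O(\lambda)$ in $C^2$, and both functions attain
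their maximum $1$ at $\theta=0$. Hence
$q_{\varphi_t}+q_{v^\theta}\ge1-|\ip{\varphi_t}{v^\theta}|\ge\theta^2/C$. Any
choice of decomposition and angles with cost $\delta'$ therefore satisfies
\begin{equation}\label{eq:theta}
\E\,\theta^2\le C(\varepsilon_t+\delta').
\end{equation}
For a choice with cost at most $2\delta_t$, we apply \eqref{eq:taylor2} to each
$\Gamma_y$ and find
\begin{align}
|\av b_\Psi-\E\,b(v)|&\le C\big(\delta_t\,\E\|\nabla b(v)\|^2\big)^{1/2}+C\|b\|\delta_t,
\label{eq:master}\\
\|\wh b\,\Psi\|^2&\le C\,\E|b(v)|^2+C\|b\|^2\delta_t .\label{eq:master2}
\end{align}
The second bound is the first one for $|b|^2$, combined with \eqref{eq:prod}.

We measure the phase by the regular observables
\begin{equation}\label{eq:omega}
\omega(u)=\frac{\ip u\eta\ip{Q_t'}u}{\ip{\varphi_t}\eta\ip{Q_t'}{\varphi_t}},\qquad
\omega_j=\omega^j\Big(1+\frac j2(1-|\omega|^2)\Big),\quad
\omega_{-j}=\overline{\omega_j}\quad(j\ge0).
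\end{equation}
The denominator is $(1-m_0)/2+O(\lambda)$. The second factor in $\omega_j$ removes
the radial derivative at $|\omega|=1$. Thus $\omega_j(\varphi_t)=1$, and at
$v^\theta$ we have
\begin{equation}\label{eq:omegajet}
\omega_j=e^{\ii j\theta}+\cO(F),\qquad
d\omega_j=\ii je^{\ii j\theta}\,\Im(e^{-\ii\theta}d\omega)+\cO(F).
\end{equation}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:phase}}

The two theorems rest on the following propositions, which are proved in Section
\ref{sec:props}.

\begin{prop}\label{prop:lyap}
Under the assumptions of Theorem \ref{thm:main}, there are $T_0\ge1$, independent
of $N$ and $\lambda$, and self-adjoint operators $\cQ_t$, $t\ge T_0$, such that
\begin{equation}\label{eq:Qbounds}
C^{-1}\delta_t(\Psi)\le\ip\Psi{\cQ_t\Psi}
\le C\big(\delta_t(\Psi)+t^{-5/2}\varepsilon_t(\Psi)\big).
\end{equation}
Along every normalized $H^2$ solution of $\ii\partial_t\Psi_t=H_N\Psi_t$, and for
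$t\ge T_0$,
\begin{equation}\label{eq:Qdot}
\frac{\mathrm d}{\mathrm dt}\ip{\Psi_t}{\cQ_t\Psi_t}\le CF\delta_t,\qquad
|\dot\varepsilon_t|\le C\big(F\varepsilon_t+\sqrt{\varepsilon_t\delta_t}+\delta_t\big).
\end{equation}
Finally, $\ip{\psi_{N,T_0}}{\cQ_{T_0}\psi_{N,T_0}}\le C/N$.
\end{prop}

\begin{prop}\label{prop:phase}
Under the assumptions of Theorem \ref{thm:phase}, there is $\kappa>0$, with
$\kappa^2\to m_0(1-m_0)$ as $\lambda\to0$, such that the following holds. If
$t_N/\sqrt N\to s\in(0,\infty)$ and $j\in\mathbb Z$, then
\[
\ip{\psi_{N,t_N}}{\wh{\omega_j}\,\psi_{N,t_N}}\to e^{-(j\mu_\infty'\kappa s)^2/2}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $F$ is integrable. Proposition \ref{prop:lyap} and Gronwall's lemma
therefore give $\delta_t(\psi_{N,t})\le C/N$ for $t\ge T_0$. By \eqref{eq:finite},
$\varepsilon_t\le C/N$ for $t\le T_0$. For later times,
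$g=(\varepsilon_t+1/N)^{1/2}$ satisfies $\dot g\le CFg+CN^{-1/2}$. Thus
\begin{equation}\label{eq:final}
\delta_t\le C/N,\qquad\varepsilon_t\le Ct^2/N\qquad(t\ge T_0).
\end{equation}
For $t\ge T_0$ take a decomposition and angles with cost at most $2\delta_t$. For
$t<T_0$ take the trivial decomposition and $\theta=0$. In both cases
$\E\Tr q_v\gamma_y\le C/N$, and the bound on $\E\,\theta^2$ follows from
\eqref{eq:theta}.

Let $u=u_y$ be a normalized eigenvector for the largest eigenvalue of $\gamma_y$,
with $\ip vu\ge0$. Then $\Tr q_u\gamma_y\le\Tr q_v\gamma_y$. Moreover
$q_u\gamma_yu=0$, so $\Tr(J_ub)\gamma_y=b(u)$ for every real $b$. The first bound
in \eqref{eq:taylor2} now gives the first bound in \eqref{eq:main}, by duality.
Next, $\|u-v\|^2=2(1-\ip vu)\le4\Tr q_v\gamma_y$. Also
$\|v^\theta-\varphi^\theta\|\le CF|\theta|$ and $F^2\,\E\,\theta^2\le C/N$. This
proves \eqref{eq:main}.

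The bounds \eqref{eq:cor1} and \eqref{eq:cor2} follow from \eqref{eq:main}, since
$\varphi^\theta_t\in\ran P_t$, $\|\varphi_t^\theta-\varphi_t\|\le C|\theta|$, and
$\||\varphi_t^\theta|^2-|\varphi_t|^2\|_1\le2|\theta|\|Q\eta\|_1\le CF|\theta|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
The case $s=0$ follows from \eqref{eq:main}. For $s>0$, \eqref{eq:master} and
\eqref{eq:omegajet} give $\av{\omega_j}=\E e^{\ii j\theta}+O(F+N^{-1/2})$ at
$t=t_N$. By Proposition \ref{prop:phase}, the Fourier coefficients of the law of
$\theta$ converge to those of the stated Gaussian, with
$\mathsf d=|\mu'_\infty|\kappa$. The formula for $\gamma^{(1)}_{N,t}$ follows from
\eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:soft}}

On bounded time intervals $\varphi_t\in L^2_tL^\infty_x$, by Strichartz estimates as
in \cite{CLL}. Since $V\in L^2$, it follows from \cite{KP} that
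$\gamma_{N,t}^{(k)}\to\kb{\varphi_t}{\varphi_t}^{\otimes k}$ uniformly on such
intervals. It remains to treat large times.

Fix a small $\epsilon>0$ and a Schwartz function $\chi$ with
$\|\chi-\varphi_+\|_{H^1}\le\epsilon$. In this proof only, set
\[
\eta=e^{\ii t\Delta}\chi,\quad f=(-\Delta-\mu)\eta,\quad c=\ip\eta f,\quad
a=\frac{\kb ff}c,\quad n=\frac{\kb\eta\eta}{\|\chi\|^2}-\|\chi\|^2 .
\]
The observables $a$ and $n^2$ are slow, of type (b). By Lemma \ref{lem:heis}, their
expectations vary by at most $C_\chi T^{-1/2}$ on $[T,\infty)$. We take first $T$
and then $N$ large. The hypothesis on $\varphi_T$ gives
\begin{equation}\label{eq:soft}
|\av a-c|+|\av{n^2}|\le C\epsilon\qquad\text{for all }t\ge T,
\end{equation}
with $C$ independent of $\epsilon$.

Let $\cE(u)=\ip u{hu}+\frac\lambda2\int(V*|u|^2)|u|^2$ be the Hartree energy. Put
$A=h+\lambda V*Q^2-\mu$ and $I=\frac\lambda2\int(V*Q^2)Q^2$. Since $Q>0$ and
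$\mu<0$, the operator $A$ is nonnegative, has kernel $\mathbb CQ$, and has a
spectral gap $g_0>0$. Conservation of mass and energy gives
$1=\|Q\|^2+\|\varphi_+\|^2$ and $\cE(\varphi)=\cE(Q)+\|\nabla\varphi_+\|^2$. Hence
$\cE(\varphi)-\mu+I=c+O(\epsilon)$.

Let $W$ be a Gaussian mollification of $\lambda V$. It is bounded and positive
definite. Testing it against the measure $N^{-1}\sum_j\delta_{x_j}-Q^2$ yields
\[
\av{W_{12}}\ge2\av{W*Q^2}-\int(W*Q^2)Q^2-C_W/N .
\]
The kinetic energy per particle is bounded uniformly in $N$ and $t$. So replacing
$W$ by $\lambda V$ costs at most $C\|W-\lambda V\|_2$, which is arbitrarily small.
It follows that $\av A\le\cE(\varphi)-\mu+I+o(1)$ as $N\to\infty$, uniformly in $t$.
With \eqref{eq:soft}, this gives $\av{A-a}\le C\epsilon$.

Let $P$ project onto $\operatorname{span}\{Q,\eta\}$. We use the identity
\begin{equation}\label{eq:min}
\ip\xi{A\xi}-\frac{|\ip{A\eta}\xi|^2}{\ip\eta{A\eta}}
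=\min_{w\in\mathbb C}\|A^{1/2}(\xi-w\eta)\|^2 .
\end{equation}
Its right-hand side is at least $g_0\|(1-P)\xi\|^2$. Since $\|A\eta-f\|\to0$ as
$t\to\infty$, we get $\av{1-P}\le C\epsilon$ for $t\ge T$, if $T$ is large.

Now apply Lemma \ref{lem:cond}. The mean values of $\Tr(1-P)\gamma_y$,
$\det(P\gamma_yP)$ and $(\Tr n\gamma_y)^2$ are $O(\epsilon)$. Also $\ip Q\eta\to0$.
So $\gamma_y$ is close to a pure state in $\ran P$ with populations $\|Q\|^2$ and
$\|\varphi_+\|^2$. More precisely,
$\E\Tr|\gamma_y-\kb{\varphi_t^{\theta_y}}{\varphi_t^{\theta_y}}|\le C\sqrt\epsilon$
for suitable $\theta_y$. We pass to $k$ particles with the inequality
$\Tr|\gamma^{(k)}-\kb vv^{\otimes k}|\le2(k\av{q_v})^{1/2}$, and let
$\epsilon\to0$.\qed

\section{Lyapunov Functional and Proof of Propositions \ref{prop:lyap} and
\ref{prop:phase}}\label{sec:lemmas}

In this section (A1) and (A2) hold, $\lambda$ is small, and $\eta=\varphi_t-Q_t$.
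We set
\[
\phi_1=\eta/\|\eta\|,\qquad P=\kb{\phi_0}{\phi_0}+\kb{\phi_1}{\phi_1},\qquad
f=(h-\mu)\eta,\qquad c=\ip\eta f,\qquad a=\kb ff/c .
\]
Then $f\perp\phi_0$ and $c\ge|\mu|\|\eta\|^2\ge1/C$. By Lemma \ref{lem:decay},
$\dot c=\cO(F)$ and $a$ is slow.

\subsection{The Lyapunov functional}

\begin{lem}\label{lem:L}
There are a scalar $e(t)$ and a real slow observable $b^\sharp$, with
$|\dot e|+\|b^\sharp\|\le CF$, such that
\[
\cL=\cE-a+(a-c)^2-e(t)-b^\sharp
\]
satisfies, for $t\ge0$ and $|\theta|\le\pi$,
\begin{align}
|\cL(v^\theta)|&\le CF^3\theta^2,&\|\nabla\cL(v^\theta)\|&\le CF^3|\theta|,\label{eq:Ljet}\\
|D\cL(v^\theta)|&\le CF^3\theta^2,&\|\nabla D\cL(v^\theta)\|&\le CF^2|\theta| .\label{eq:DLjet}
\end{align}
\end{lem}

\begin{proof}
At $v=v^\theta$ we have $\cE(v)=\cE(Q)+\ip\eta{h\eta}+\cO(F)$ and $a(v)=c+\cO(F)$.
We also have
\[
hv+\lambda\cG(v)=\mu v+f+\cO(F),\qquad av=f+\cO(F).
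\]
Choose $e(t)$ so that $b=\cE-a+(a-c)^2-e$ vanishes at $\varphi_t$. Then
$\dot e=\cO(F)$, and the jet of $b$ on the circle is $\cO(F)$.

Suppose more generally that $b-\cE$ is regular and that the jet of $b$ on the circle
is $\cO(F^p)$, with $p\in\{1,2\}$. The jet is a polynomial expression in $v$ and
$\bar v$. By Lemma \ref{lem:circle}, the operator $A(\theta)=J_{v^\theta}b$ is
therefore a finite sum $\sum_je^{\ii j\theta}A_j$ up to $\cO(F^4)$. Each monomial of
$A_j$ contains a factor $\cO(F^p)$. Thus
\[
b'(u)=\sum_j\omega_j(u)\ip u{A_ju}
\]
is real and slow, with norm $O(F^p)$. Differentiate
$\ip{v^\theta}{A(\theta)v^\theta}=b(v^\theta)$ in $\theta$. Since $A(\theta)$ and $b$
have the same gradient at $v^\theta$, we get $\ip v{\partial_\theta A\,v}=0$. By
\eqref{eq:omegajet}, $b'(v)=b(v)+\cO(F^{p+1})$ and
\[
db'(v)=db(v)+\ip v{\partial_\theta A\,v}\Im(e^{-\ii\theta}d\omega)+\cO(F^{p+1})
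=db(v)+\cO(F^{p+1}).
\]
So the jet of $b-b'$ on the circle is $\cO(F^{p+1})$.

We carry out this step twice, and then subtract $J_{\varphi_t}$ of the result. This
defines $b^\sharp$. The jet of $\cL$ on the circle is $\cO(F^3)$, and it vanishes at
$\theta=0$. By \eqref{eq:chain}, $D\cL(v)=\cO(F^3)$ and $\nabla D\cL(v)=\cO(F^2)$,
and this jet also vanishes at $\theta=0$. Taylor's formula in $\theta$ gives
\eqref{eq:Ljet} and \eqref{eq:DLjet}.
\end{proof}

The observable $\Lambda=\cE-\cL$ is slow, and $D\cL=-D\Lambda$ by conservation of
energy. We define
\[
\mathbb L_t=H_N/N-\wh\Lambda .
\]
Its coercivity rests on the following fact about one-particle density matrices.

\begin{lem}\label{lem:geom}
Let $\gamma\ge0$ have trace one, and let $v=v^\theta$ minimize $x=\Tr q_v\gamma$ over
the circle. Then $x\le C\Sigma$, where
\[
\Sigma=\Tr q_v(1-P)q_v\gamma+\det(P\gamma P)+(\Tr a\gamma-a(v))^2 .
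\]
\end{lem}

\begin{proof}
We have $v^\theta=\eta+e^{\ii\theta}z\phi_0+O(\lambda)$ in $C^1$, and
$PaP=c\|\eta\|^{-2}\kb{\phi_1}{\phi_1}$. Fix a small constant $\epsilon_0$, and let
$|\lambda|\le\epsilon_0$. If $\Sigma\ge\epsilon_0$, there is nothing to prove.
Otherwise $\gamma$ is within $C\sqrt{\epsilon_0}$ of a pure state in $\ran P$ whose
$\phi_1$-population is $\|\eta\|^2$. Hence $x\le C\sqrt{\epsilon_0}$.

Let $\tilde v=Pv/\|Pv\|=v+O(\lambda)$. Complete it to an orthonormal basis of
$\ran P$ by
\[
\tau=|z|\phi_1-e^{\ii(\theta+\vartheta)}\|\eta\|\phi_0+O(\lambda).
\]
Then $\tau\perp v$. For $\zeta\perp v$ we have
$\ip{Pv}\zeta=-\ip{(1-P)v}{(1-P)\zeta}$, so that
$\|\zeta-\ip\tau\zeta\tau\|\le2\|(1-P)\zeta\|$. The vector $w=q_v\gamma v$ satisfies
$\kb ww\le q_v\gamma q_v$. With $\alpha=\ip\tau w$, we obtain
\[
x\le\ip\tau{\gamma\tau}+4\Sigma,\qquad\|w-\alpha\tau\|\le2\sqrt\Sigma .
\]
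Minimality gives $\Re\ip{\partial_\theta v}w=0$. In addition,
$\Tr a\gamma-a(v)=2\Re\ip{av}w+O(x)$. Since
\[
\ip\tau{\partial_\theta v}=-\ii|z|\|\eta\|+O(\lambda),\qquad
\ip\tau{av}=|z|c/\|\eta\|+O(\lambda),
\]
these two relations imply $|\alpha|\le C(\sqrt\Sigma+x)$. Finally,
$\ip\tau{\gamma\tilde v}=\alpha+O(|\lambda|\sqrt x)$ and
$\ip{\tilde v}{\gamma\tilde v}\ge1/2$. Hence
\[
\ip\tau{\gamma\tau}\le2\det(P\gamma P)+2|\ip\tau{\gamma\tilde v}|^2
\le C(\Sigma+x^2+\lambda^2x).
\]
For small $\epsilon_0$, the last two terms are at most $x/2$ in total.
\end{proof}

\begin{lem}\label{lem:coercive}
For sufficiently large $T_0$ and all $t\ge T_0$,
\[
C^{-1}\delta_t-CF^3\varepsilon_t-C/N\le\ip\Psi{\mathbb L_t\Psi}
\le C\delta_t+CF^3\varepsilon_t .
\]
\end{lem}

\begin{proof}
Let $K=h-\mu-a$. On $\ran P_c$, the form of $h-\mu$ is equivalent to the squared
$H^1$ norm. Also $K\phi_0=O(\lambda)\phi_0$, and $P$ is bounded from $L^2$ to $H^1$.
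So \eqref{eq:min}, applied to $h-\mu$ on $\ran P_c$, gives
\begin{equation}\label{eq:K}
K\ge C^{-1}(1-P)(1-\Delta)(1-P)-C|\lambda| .
\end{equation}
Take any decomposition and angles, with cost $\delta'$. Fix $y$, and write
$v=v^{\theta_y}$, $q=q_v$ and $x_1=\Tr q(1-\Delta)q\gamma_y$. Up to a scalar,
\[
\cL=K+\tfrac\lambda2V_{12}+(a-a(v))^2+2(a(v)-c)a-b^\sharp .
\]
We subtract $J_v$ from each term and take the expectation in $\Gamma_y$.
\begin{itemize}
\item We have $K-J_vK=q(K-K(v))q$, and $K(v)=O(\lambda)$ because $K\eta=0$.
\item The operator $V_{12}-q_1q_2V_{12}q_1q_2$ has norm at most
$C\|V\|_2\|v\|_\infty$. The operator $q_1q_2V_{12}q_1q_2$ has zero jet at $v$, and
$|V_{12}|\le C(1-\Delta_1)$. By \eqref{eq:taylor2}, the interaction contributes
$O(|\lambda|(x_1+1/N))$.
\item The square $(a-a(v))^2$ has zero jet at $v$. By \eqref{eq:prod} and
\eqref{eq:taylor2}, its expectation lies between $(\Tr a\gamma_y-a(v))^2-C/N$ and
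$C(x_1+1/N)$.
\item The last two terms have norm $O(F)$, so they contribute $O(F(x_1+1/N))$.
\end{itemize}
By \eqref{eq:Ljet}, $|\Tr(J_v\cL)\gamma_y|\le CF^3(\theta^2+x_1)$. The interaction in
$H_N/N$ carries an extra factor $1-1/N$, which changes the expectation by
$O(|\lambda|(1+x_1)/N)$. Averaging over $y$ and using \eqref{eq:theta} proves the
upper bound.

For the lower bound, take the decomposition of Lemma \ref{lem:cond} and the angles
of Lemma \ref{lem:geom}. That lemma and \eqref{eq:K} give
\[
x_1\le C\big(\Tr qKq\gamma_y+(\Tr a\gamma_y-a(v))^2+\det(P\gamma_yP)+|\lambda|x_1\big).
\]
Therefore
$\ip\Psi{\mathbb L_t\Psi}\ge(C^{-1}-C|\lambda|-CF)\delta'-CF^3\varepsilon_t-C/N$. For
small $\lambda$ and large $T_0$ this proves the claim, since $\delta'\ge\delta_t$.
\end{proof}

\subsection{Motion of the phase}

The phase is driven by the fluctuation of the radiated mass,
\[
n(u)=|\ip{\phi_1}u|^2-|\ip{\phi_1}{\varphi_t}|^2 .
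\]

\begin{lem}\label{lem:phaseeq}
The observable $r_j=D\omega_j-\ii j\mu'\omega_jn$ has norm $O(1)$, and its jet on
the circle is $O(F)$.
\end{lem}

\begin{proof}
The norm bound follows from Lemma \ref{lem:heis}. Below, $\equiv$ means that the jets
on the circle differ by $O(F)$. By \eqref{eq:chain}, both $|\omega|-1$ and
$D|\omega|$ are $O(F)$ on the circle. Since $\omega_j$ has no radial derivative at
$|\omega|=1$, it follows that $D\omega_j\equiv\ii j\omega_jD\arg\omega$.

The factor $\ip u\eta$ and the denominator in \eqref{eq:omega} contribute $O(F)$ to
$D\arg\omega$, and $\partial_tQ'_t=-\ii\mu Q'_t+\cO(F)$. Hence
\[
D\arg\omega\equiv-\Re\frac{\ip{Q_t'}{(h-\mu)u+\lambda\cG(u)}}{\ip{Q_t'}u}.
\]
Put $u=v^\theta+\zeta$, with $\zeta=e^{\ii(\theta+\vartheta)}\xi$ tangent to the
sphere. All terms containing $\eta$ are $O(F)$. Up to such terms, the denominator is
$e^{\ii\theta}/2$ at $\xi=0$, and to first order in $\xi$ the numerator is
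$e^{\ii\theta}\ip{Q'}{M\xi+B\bar\xi}$. By \eqref{eq:kernel}, the value of
$D\arg\omega$ is $O(F)$, and its differential is
\[
-2\mu'\Re\ip{e^{\ii\theta}Q_t}\zeta=2\mu'\Re\ip\eta\zeta=\mu'\,dn(v^\theta)\zeta
\]
up to $O(F\|\zeta\|)$. Thus $D\arg\omega\equiv\mu'n$.
\end{proof}

We also need a central limit theorem at a fixed time. Such theorems are due to Ben
Arous, Kirkpatrick and Schlein \cite{BKS}. We include a short proof for our setting.

\begin{lem}\label{lem:clt}
Fix $T$, and let $X=\sqrt N\,\wh n$ at time $T$. There is $\kappa_T\ge0$ such that
\[
\ip{\psi_{N,T}}{e^{\ii\sigma X}\psi_{N,T}}\to e^{-\sigma^2\kappa_T^2/2},
\]
locally uniformly in $\sigma$. Moreover, $\kappa_T^2\to m_0(1-m_0)$ as
$\lambda\to0$.
\end{lem}

\begin{proof}
Let $\ii G_t$ solve the Hartree equation linearized at $\varphi_t$, with
$G_T=\ip{\phi_1}{\varphi_T}\phi_1$. The linearized flow is symplectic, so
$\Re\ip{G_t}{\zeta_t}$ is constant for each of its solutions $\zeta_t$. The choice
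$\zeta_t=\ii\varphi_t$ shows that $\ip{G_t}{\varphi_t}$ is real. Put
$g_t=q_{\varphi_t}G_t$ and $b_t=\kb{g_t}{\varphi_t}+\kb{\varphi_t}{g_t}$. Then
$b_t(\varphi_t)=0$, and $db_t(\varphi_t)\zeta_t$ is constant for tangent solutions
$\zeta_t$. So $Db$ has zero jet at $\varphi_t$. Also $b_T=J_{\varphi_T}n$.

Let $X_0=\sqrt N\,\wh{b_0}$. The vector $\Xi=e^{\ii\sigma X_0}\varphi^{\otimes N}$ is a
product state whose orbital is within $O(N^{-1/2})$ of $\varphi$. Hence
$\|\wh{q_\varphi}\Xi\|\le C_T/N$. By \eqref{eq:finite}, \eqref{eq:taylor1} and Lemma
\ref{lem:heis},
\[
\|(Xe^{-\ii TH_N}-e^{-\ii TH_N}X_0)\Xi\|\le C_TN^{-1/2}.
\]
By Duhamel's formula in $\sigma$, the characteristic function in the statement
differs by $o(1)$ from
\[
\ip{\varphi^{\otimes N}}{e^{\ii\sigma X_0}\varphi^{\otimes N}}=\cos^N(\sigma\|g_0\|/\sqrt N).
\]
So $\kappa_T=\|g_0\|$. This is continuous in $\lambda$. For $\lambda=0$ we have
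$G_0=P_c\varphi$, which gives $\|g_0\|^2=m_0(1-m_0)$.
\end{proof}

\subsection{Proof of Propositions \ref{prop:lyap} and \ref{prop:phase}}\label{sec:props}

\begin{proof}[Proof of Proposition \ref{prop:lyap}]
Define
\[
\cQ_t=\mathbb L_t+t^{-5/2}\,\wh{q_{\varphi_t}}+C_0/N .
\]
Since $F^3\le t^{-9/2}$, Lemma \ref{lem:coercive} gives \eqref{eq:Qbounds} for large
$C_0$ and $T_0$.

The Hamiltonian $H_N$ is conserved and $\Lambda$ is slow. Hence Lemma \ref{lem:heis},
\eqref{eq:master}, \eqref{eq:DLjet} and \eqref{eq:theta} give
\begin{equation}\label{eq:Ldot}
\Big|\frac{\mathrm d}{\mathrm dt}\ip{\Psi_t}{\mathbb L_t\Psi_t}\Big|
\le CF^3(\varepsilon+\delta)+CF^2\sqrt{(\varepsilon+\delta)\delta}+CF\delta
\le CF\delta+CF^3\varepsilon .
\end{equation}

Next let $b=Dq_{\varphi_t}$. It has norm $O(1)$ and zero jet at $\varphi_t$, so
$\|\nabla b(v^\theta)\|\le C|\theta|$. The overlap
\[
\ip{\varphi_t}{v^\theta}=\|\eta\|^2+e^{\ii\theta}\|Q\|^2+\cO(F)
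\]
has time derivative $\cO(F)$. By \eqref{eq:chain}, $b(v^\theta)=\cO(F)$, and hence
$|b(v^\theta)|\le CF\theta^2$. Now Lemma \ref{lem:heis} and \eqref{eq:master} give the
second inequality in \eqref{eq:Qdot}. Combining it with \eqref{eq:Ldot}, we find
\[
\frac{\mathrm d}{\mathrm dt}\ip{\Psi_t}{\cQ_t\Psi_t}
\le CF\delta-\Big(\frac52t^{-7/2}-Ct^{-4}\Big)\varepsilon+Ct^{-5/2}\sqrt{\varepsilon\delta}.
\]
The last term is at most $t^{-7/2}\varepsilon+Ct^{-3/2}\delta$. For large $T_0$, this
proves the first inequality in \eqref{eq:Qdot}.

Finally, $\ip{\varphi^{\otimes N}}{\mathbb L_0\varphi^{\otimes N}}=\cL(\varphi)+O(1/N)=O(1/N)$.
On $[0,T_0]$ we have $\varepsilon_t(\psi_{N,t})\le C/N$ by \eqref{eq:finite}. Since
$D\cL$ has zero jet at $\varphi_t$, \eqref{eq:taylor2} shows that the expectation of
$\mathbb L_t$ has derivative $O(1/N)$ there. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:phase}]
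Fix $T\ge T_0$, and let $X$ be as in Lemma \ref{lem:clt}. For $t\ge T$ define
\[
\Psi_t^\sigma=e^{-\ii(t-T)H_N}e^{\ii\sigma X}\psi_{N,T},\qquad
\Phi(t,\sigma)=\ip{\psi_{N,t}}{\wh{\omega_j}\,\Psi_t^\sigma}.
\]
We only use $|\sigma|\le2|j\mu'_\infty|s$. The constants below may depend on $j$ and
on an upper bound for $|\lambda|s$, but not otherwise on $\lambda$, and not on $T$.

\medskip\noindent\emph{Step 1. The states $\Psi_t^\sigma$ stay near the circle.}
Up to a phase, $e^{\ii\sigma X}=R^{\otimes N}$, where
$R=1+(e^{\ii\sigma/\sqrt N}-1)\kb{\phi_1}{\phi_1}$ at time $T$. We have
$\|R-1\|_{L^2\to H^1}\le CN^{-1/2}$. Applying $R$ to a decomposition of $\psi_{N,T}$
shows that $\Psi_T^\sigma$ satisfies \eqref{eq:final} at time $T$. By Proposition
\ref{prop:lyap} and the argument that led to \eqref{eq:final}, $\Psi_t^\sigma$
satisfies it for all $t\ge T$. In particular,
$\ip{\Psi_t^\sigma}{\cQ_t\Psi_t^\sigma}\le C/N$ and $\E\,\theta^2\le Ct^2/N$.

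\medskip\noindent\emph{Step 2. The radiated mass is almost conserved.}
The function $n(v^\theta)$ is $\cO(F)$ and vanishes at $\theta=0$. Write it as
$\sum_ln_le^{\ii l\theta}+\cO(F^4)$ with $n_l=\cO(F)$ and $\sum_ln_l=0$. Put
$\tilde n=n-\sum_ln_l\omega_l$. This observable is slow, and
$\tilde n(v^\theta)=\cO(F^2)$ vanishes at $\theta=0$. By \eqref{eq:chain},
$|D\tilde n(v^\theta)|\le CF^2|\theta|$. Also
$|(n-\tilde n)(v^\theta)|\le CF|\theta|$. From \eqref{eq:master2} and Step 1,
\[
\sqrt N\,\|\wh{D\tilde n}\,\Psi_t^\sigma\|\le C(F^2t+F),\qquad
\sqrt N\,\|(\wh n-\wh{\tilde n})\Psi_t^\sigma\|\le CFt .
\]
We integrate from $T$ to $t$, using Lemma \ref{lem:heis}, and obtain
\begin{equation}\label{eq:mass}
\big\|\sqrt N\,\wh n\,\Psi_t^\sigma+\ii\partial_\sigma\Psi_t^\sigma\big\|
=\big\|\sqrt N\,\wh n\,\Psi_t^\sigma-e^{-\ii(t-T)H_N}X\Psi_T^\sigma\big\|\le CT^{-1/2}.
\end{equation}

\medskip\noindent\emph{Step 3. A transport equation.}
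By Lemma \ref{lem:phaseeq}, \eqref{eq:master} and \eqref{eq:Qbounds}, the real and
imaginary parts of $\wh{r_j}$ lie between $\pm C(F+\cQ_t)$ as quadratic forms. Step 1
and the Cauchy--Schwarz inequality give
$|\ip{\psi_{N,t}}{\wh{r_j}\Psi_t^\sigma}|\le C(F+1/N)$. Together with Lemma
\ref{lem:heis}, \eqref{eq:prod} and \eqref{eq:mass}, this yields
\[
\Big|\partial_t\Phi-\frac{j\mu'}{\sqrt N}\partial_\sigma\Phi\Big|
\le C\Big(F+\frac1N+\frac{|\lambda|}{\sqrt{NT}}\Big).
\]
We integrate over $[T,t_N]$ along the characteristic
$\sigma(t)=jN^{-1/2}\int_t^{t_N}\mu'$. It satisfies $\sigma(t_N)=0$ and
$\sigma(T)\to j\mu'_\infty s$. At time $T$ we have
$\|(\wh{\omega_j}^{\,*}-1)\psi_{N,T}\|\to0$, because $\omega_j(\varphi_T)=1$. Lemma
\ref{lem:clt} therefore gives
\begin{equation}\label{eq:limit}
\limsup_{N\to\infty}\Big|\Phi(t_N,0)-e^{-(j\mu'_\infty\kappa_Ts)^2/2}\Big|\le CT^{-1/2}.
\end{equation}

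\medskip\noindent\emph{Step 4. The limit $T\to\infty$.}
Apply \eqref{eq:limit} with $j=1$ and $s=1/|\mu'_\infty|$. Since $V_0\neq0$, the
product $|\lambda|s$ is bounded. The quantity $\Phi(t_N,0)$ does not depend on $T$.
Hence
\[
\big|e^{-\kappa_T^2/2}-e^{-\kappa_{T'}^2/2}\big|\le CT^{-1/2}\qquad(T'\ge T),
\]
uniformly in $\lambda$. With the last statement of Lemma \ref{lem:clt}, this shows
that $\kappa=\lim_{T\to\infty}\kappa_T$ exists in $(0,\infty)$ for small $\lambda$, and
that $\kappa^2\to m_0(1-m_0)$ as $\lambda\to0$. Letting $T\to\infty$ in
\eqref{eq:limit} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BKS} G. Ben Arous, K. Kirkpatrick, B. Schlein, A central limit theorem in
many-body quantum dynamics, \emph{Comm. Math. Phys.} 321 (2013).
\bibitem{BBM} N. Benedikter, C. Boccato, U. Morellini, Norm approximation with linear
growth of error for bosonic dynamics in the mean-field regime, arXiv:2611.23493.
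\bibitem{BH} F. Brand\~ao, A. Harrow, Quantum de Finetti theorems under local
measurements with applications, \emph{Comm. Math. Phys.} 353 (2017).
\bibitem{BS} C. Brennecke, B. Schlein, Gross--Pitaevskii dynamics for Bose--Einstein
condensates, \emph{Anal. PDE} 12 (2019).
\bibitem{CLL} L. Chen, J. O. Lee, J. Lee, Rate of convergence towards Hartree dynamics
with singular interaction potential, \emph{J. Math. Phys.} 59 (2018); arXiv:1708.07278.
\bibitem{CLS} L. Chen, J. O. Lee, B. Schlein, Rate of convergence towards Hartree
dynamics, \emph{J. Stat. Phys.} 144 (2011).
\bibitem{DL} C. Dietze, J. Lee, Uniform in time convergence to Bose--Einstein
condensation for a weakly interacting Bose gas with an external potential, in
\emph{Quantum Mathematics II}, Springer, 2023.
\bibitem{ES} L. Erd\H{o}s, B. Schlein, Quantum dynamics with mean field interactions:
a new approach, \emph{J. Stat. Phys.} 134 (2009).
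\bibitem{EY} L. Erd\H{o}s, H.-T. Yau, Derivation of the nonlinear Schr\"odinger equation
from a many body Coulomb system, \emph{Adv. Theor. Math. Phys.} 5 (2001).
\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability and
completeness in the energy space for nonlinear Schr\"odinger equations with small
solitary waves, \emph{Int. Math. Res. Not.} (2004).
\bibitem{Hepp} K. Hepp, The classical limit for quantum mechanical correlation
functions, \emph{Comm. Math. Phys.} 35 (1974).
\bibitem{KP} A. Knowles, P. Pickl, Mean-field dynamics: singular potentials and rate of
convergence, \emph{Comm. Math. Phys.} 298 (2010).
\bibitem{KR} R. K\"onig, R. Renner, A de Finetti representation for finite symmetric
quantum states, \emph{J. Math. Phys.} 46 (2005).
\bibitem{Lee} J. Lee, On the time dependence of the rate of convergence towards Hartree
dynamics for interacting bosons, \emph{J. Stat. Phys.} 176 (2019).
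\bibitem{LY} M. Lewenstein, L. You, Quantum phase diffusion of a Bose--Einstein
condensate, \emph{Phys. Rev. Lett.} 77 (1996).
\bibitem{NRS} P. T. Nam, S. Rademacher, A. Soffer, Dispersive estimates and long-time
validity for Bogoliubov dynamics of interacting Bose gases, arXiv:2511.12748.
\bibitem{Pickl} P. Pickl, A simple derivation of mean field limits for quantum systems,
\emph{Lett. Math. Phys.} 97 (2011).
\bibitem{PW} C.-A. Pillet, C. E. Wayne, Invariant manifolds for a class of dispersive,
Hamiltonian, partial differential equations, \emph{J. Differential Equations} 141 (1997).
\bibitem{RS} I. Rodnianski, B. Schlein, Quantum fluctuations and rate of convergence
towards mean field dynamics, \emph{Comm. Math. Phys.} 291 (2009).
\bibitem{SW} A. Soffer, M. I. Weinstein, Multichannel nonlinear scattering for
nonintegrable equations, \emph{Comm. Math. Phys.} 133 (1990).
\bibitem{Spohn} H. Spohn, Kinetic equations from Hamiltonian dynamics: Markovian limits,
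\emph{Rev. Mod. Phys.} 52 (1980).
\bibitem{Weinstein} M. I. Weinstein, Lyapunov stability of ground states of nonlinear
dispersive evolution equations, \emph{Comm. Pure Appl. Math.} 39 (1986).
\bibitem{WWG} E. M. Wright, D. F. Walls, J. C. Garrison, Collapses and revivals of
Bose--Einstein condensates formed in small atomic samples, \emph{Phys. Rev. Lett.} 77
(1996).
\bibitem{Yajima} K. Yajima, The $W^{k,p}$-continuity of wave operators for
Schr\"odinger operators, \emph{J. Math. Soc. Japan} 47 (1995).
\end{thebibliography}

\end{document}
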